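\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\baselineskip=17pt

\title[Distribution of Fourier coefficients]{On the $p$-adic distribution of
Fourier coefficients of Siegel theta series}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the limiting distribution of the Fourier coefficients of
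Siegel theta series of odd degree $n\geq 5$ and weight $\frac{n+1}{2}$,
attached to maximal lattices of odd determinant. For almost all
squarefree discriminants the normalized coefficients on the represented genus
are jointly equidistributed modulo every integer, subject only to
Siegel's linear relation. At the real place they obey a Gaussian law,
which is independent of the $p$-adic ones.
The Galois representations of Serre's theory in degree one are replaced
by Kneser neighbours and unipotent flows.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
Serre's work on congruences for elliptic modular forms has two sides.
One is the theory of $p$-adic modular forms \cite{Ser1}. The other is the
question of how the Fourier coefficients are spread over the residue classes
mod $p^s$, which he attacked by means of Galois representations and
Chebotarev's theorem (\cite{Ser2}; see \cite{BS} for precise asymptotics).
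B\"ocherer and Nagaoka \cite{BN} carried basic results of the first kind over
to Siegel modular forms. Much less is known about the second question,
because in higher degree the Fourier coefficients
cannot be expressed by Hecke eigenvalues. B\"ocherer and Das \cite{BD}
obtain lower bounds for the number of coefficients not divisible by $p$ by
a reduction to degree one. We know of no earlier case
in which the distribution mod $p$ has been found without an explicit formula
for the coefficients.

In this paper we find it for a natural family of Siegel modular forms.
Let $n\geq 5$ be odd and let $L^{(1)},\dots,L^{(h)}$ represent a genus of
positive definite maximal even lattices of rank $n+1$ and odd determinant
$\Delta$, for instance the even unimodular lattices of rank $16,24,32,\dots$.
We write
\[
\frac{1}{\#O(L^{(i)})}\,\theta^n_{L^{(i)}}=\sum_T a_i(T)\,\boldsymbol{q}^T .
\]
For squarefree $D>1$ prime to $2\Delta$, the $T$ with $\det(2T)=2D\Delta$ which
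occur in these series form one genus $\cG_D$. On $\cG_D$ the $a_i(T)$
are integers, and Siegel's theorem says that their sum is $2^{\omega(D)-1}$,
where $\omega(D)$ is the number of primes dividing $D$.
Our main result (Theorem \ref{th:main}) is that this is the only constraint:
{\it if $D\to\infty$ outside a set of density zero and $T$ runs over $\cG_D$,
then
\[
\big(a_1(T),\dots,a_{h-1}(T)\big)
\]
becomes equidistributed in $(\Z/M\Z)^{h-1}$ for every $M$.} Thus
the limit law in $\Z_p^{h-1}$ is Haar measure for every prime $p$, and different
primes are independent. The theorem also contains a central limit theorem for
the real fluctuations of the coefficients, and the same laws hold if we order
the $T$ by their determinant (Corollary \ref{cor:det}).

Nothing of this kind is true for $n=1$. For the two binary lattices of determinant
$23$, the number $2a_1(D)-a_2(D)$ is a coefficient of $\eta(z)\eta(23z)$.
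If $D$ is a product of distinct split primes, it is a power of $2$ up to sign.

The starting point of the proof is that the lattices containing a given
$T\in\cG_D$ are the vertices of a cube of dimension $\omega(D)$, whose edges join
neighbours in the sense of Kneser \cite{Kn}. The coefficient $a_i(T)$ counts
the pairs of opposite vertices in the class of $L^{(i)}$.
In Section \ref{sec:3} we treat a cube chosen at random among {\it all} cubes.
This needs only a spectral gap for the neighbour operators, the tool used
by Chenevier \cite{Ch} for a single edge. The cubes coming from $\cG_D$, however, are only
about the square root of all cubes in number, and in a question about
residue classes no vertex may be neglected. Section \ref{sec:4} deals with this
difficulty. We cut the cube along $j$ large prime factors of $D$ and prove that
$2^{j-1}$ of the resulting faces, one from each opposite pair, become independent.

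Unipotent flows were brought into the representation problem for
quadratic forms by Ellenberg and Venkatesh \cite{EV}; see \cite{ELMW} for
asymptotic formulas in codimension at least three, and \cite{KWY} for
a case of codimension two, treated by diagonal flows. Those results concern the
existence and the approximate number of representations.
We cannot simply quote the measure classification \cite{Ra} or its effective versions
\cite{EMV,ELMW}, because our ambient space grows with $D$ and we must know how the
admissible rate of growth depends on the number of factors.
We therefore carry out the shearing argument of Ratner directly, with a spectral
gap in place of the ergodic theorem as in \cite{EMV}, and we combine it with a count of pairs of
vectors in the manner of Linnik \cite{Li}. Each further cut then costs a factor $2$ in an
exponent, while the logarithms of successive prime factors of a typical
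integer differ by a factor $e$. The proof works because $2<e$.

We should point out that the cube is special to the weight $\frac{n+1}{2}$.
Our method says nothing about general Siegel modular forms of larger weight,
and we do not treat $n=3$.

\section{Preliminary}
\label{sec:2}
\subsection{Siegel theta series}
\label{sec:2.1}
Throughout, $n\geq 5$ is odd, $m=n+1$, and $(V,Q)$ is a positive definite quadratic
space of dimension $m$ over $\Q$, with bilinear form
$B(x,y)=Q(x+y)-Q(x)-Q(y)$. We use the standard theory of quadratic forms as in
\cite{Ki}. Let $\cL$ be the set of lattices in $V$ which are maximal among those with
$Q(L)\subset\Z$. It is a genus, and we assume that its determinant $\Delta$
(with respect to $B$) is odd. Constants may always depend on $V$.
We write $L_q=L\otimes\Z_q$, and $L^{\#}$ for the dual lattice. By maximality,
\begin{equation}
\label{eq:aniso}
\nu_q(Q(x))=-1\qquad\text{for all }x\in L_q^{\#}\setminus L_q ,
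\end{equation}
and $L_q^{\#}/L_q$ is a vector space over $\mathbb{F}_q$ of dimension at most two.

Let $L^{(1)},\dots,L^{(h)}$ represent the classes in $\cL$, where $h\geq2$.
We identify positive definite half-integral matrices with
lattices, and we denote by $r_i(T)$ the number of representations of $T$ by $L^{(i)}$. Then
\[
\theta^n_{L^{(i)}}=\sum_{T\geq 0}r_i(T)\boldsymbol{q}^T,\qquad
\boldsymbol{q}^T=\e(\mathrm{tr}(TZ)),\quad \e(t)=\exp(2\pi\sqrt{-1}\,t),
\]
is a Siegel modular form of degree $n$ and weight $\frac{n+1}{2}$.
A {\it class function} is an $O(V)$-invariant map $\varphi:\cL\to\R$. We put
\[
a_i(T)=\frac{r_i(T)}{\#O(L^{(i)})},\qquad
a_\varphi(T)=\sum_{i=1}^h\varphi(L^{(i)})\,a_i(T).
\]
\begin{defin}
An integer $D>1$ is {\it admissible} if it is squarefree and prime to $2\Delta$.
For such $D$ we denote by $\cG_D$ the set of classes of $T$ of rank $n$ with
$\det(2T)=2D\Delta$ which are represented by some $L^{(i)}$.
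\end{defin}
Every finite set of isometry classes, in particular $\cG_D$, is given the
probability measure in which a class has weight proportional to the reciprocal
of the order of its automorphism group. We denote probabilities and mean values by
$\mathbb{P}$ and $\mathbb{E}$. As $m\geq 6$, Siegel's theorem gives
\begin{equation}
\label{eq:rho}
\varrho(D):=\sum_{i=1}^h\frac{r_i(D)}{\#O(L^{(i)})}\asymp D^{\frac m2-1}
\qquad(D\text{ admissible}).
\end{equation}

\subsection{Cubes of neighbours}
\label{sec:2.2}
Let $N\geq1$ be squarefree and prime to $2\Delta$. A lattice $L'\in\cL$ is an
$N$-{\it neighbour} of $L\in\cL$ if $[L:L\cap L']=N$. Taking the image of $NL'$ in $L/NL$
identifies the $N$-neighbours of $L$ with the isotropic lines mod $N$, that is,
with the choices of an isotropic line in $L/qL$ for each $q\mid N$. Their number is at most
$N^m$, and it is $O(N^{m-2+\varepsilon})$. For $d\mid N$ let $L(d)$ be the lattice which agrees with $L'$ at
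the primes dividing $d$ and with $L$ at all other primes. We call $(L(d))_{d\mid N}$
the {\it cube} of $(L,L')$.

\begin{lem}
\label{lem:cube}
Let $D$ be admissible.\\
a) $\cG_D$ consists of the classes of the lattices $T=L\cap v^\perp$, where
$L\in\cL$, $v\in L$ and $Q(v)=D$.\\
b) For such $L,v,T$ let $s$ be the reflection in $v$. Then $sL$ is the $D$-neighbour
of $L$ belonging to the line of $v$. The members of $\cL$ containing $T$
are precisely the lattices $L(d)$ in the cube of $(L,sL)$. They all contain $v$, and
$sL(d)=L(D/d)$.\\
c) For every prime $P\mid D$ we have
$a_\varphi(T)=\sum_{d\mid \frac DP}\varphi(L(d))$.
\end{lem}
\begin{proof}
a) Let $v\in L$ be primitive with $Q(v)=c^2D$, $c\in\mathbb{N}$. Then $B(v,L)=\Z$.
Indeed, otherwise $v/q\in L^{\#}\setminus L$ for some $q\mid\Delta$, which
contradicts \eqref{eq:aniso}. Hence $L\cap v^\perp$ has determinant $2c^2D\Delta$.
This shows that the lattices in question belong to $\cG_D$. Conversely, if $T\subset L$ has
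determinant $2D\Delta$, then a generator $v$ of $L\cap T^\perp$ is of the above kind, and comparison of
determinants gives $c=1$ and $T=L\cap v^\perp$.

b) An element of an integral $\Z_q$-lattice containing $T_q$ has the form $x=t+cv$ with
$t\in T_q^{\#}$ and $Q(x)\in\Z_q$. We claim that $x\in L_q\cup sL_q$.
If $q\nmid 2D$, then $L_q=T_q\perp\Z_qv$, and \eqref{eq:aniso} forces $t\in T_q$ and
$c\in\Z_q$. If $q\mid 2D$, then $L_q$ is unimodular. We choose
$x_0=t_0+\frac{v}{2D}\in L_q$ with $t_0\perp v$; then $t_0$ generates $T_q^{\#}/T_q$.
Modulo $T_q$ we may write $x=at_0+b\frac{v}{2D}$ with $a\in\Z_q$, and
\[
Q(x)-Q(ax_0)=\frac{b^2-a^2}{4D}\in\Z_q .
\]
So $b\equiv\pm a \pmod{2D\Z_q}$, which proves the claim. A group contained in
$L_q\cup sL_q$ is contained in $L_q$ or in $sL_q$. The formula
$sx=x-B(x,v)v/D$ shows that $sL_q=L_q$ for $q\nmid D$, and that for $q\mid D$ the lattice
$sL_q$ is the neighbour belonging to the line of $v$. This gives b).

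c) Each embedding of $T$ into $L^{(i)}$ has exactly two extensions to an
isometry of $V$. Therefore
$2r_i(T)=\#O(L^{(i)})\cdot\#\{d\mid D: L(d)\cong L^{(i)}\}$.
Now $L(d)\cong L(D/d)$, and exactly one of $d$ and $D/d$ is prime to $P$.
\end{proof}

\subsection{The genus as a homogeneous space}
\label{sec:2.3}
For each admissible $D$ we fix $L,v,T$ as in Lemma \ref{lem:cube}, and we put
\[
W=v^\perp,\qquad H=\mathrm{Spin}(W),\qquad \Omega=H(\Q)\backslash H(\Af).
\]
The group $H$ acts on $V$ and fixes $v$. Let $\mu$ be the invariant
probability measure on $\Omega$.

\begin{lem}
\label{lem:measure}
Let $g\in\Omega$ be distributed according to $\mu$. Then $gT$ is a random element of
$\cG_D$. For each $d\mid D$, the class of the pair $(gL(d),v)$ is distributed like
that of $(L^{(i)},v')$, where every pair $(i,v')$ with $v'\in L^{(i)}$, $Q(v')=D$ has probability
$(\#O(L^{(i)})\varrho(D))^{-1}$. Moreover
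\begin{equation}
\label{eq:mass}
\sum_{T'\in\cG_D}\frac1{\#O(T')}=2^{-\omega(D)}\varrho(D).
\end{equation}
\end{lem}
\begin{proof}
For every $q$, either $L_q$ is unimodular or $2D$ is a unit. So by Witt's
theorem $O(L_q)$ is transitive on the vectors with $Q(x)=D$, and the members of $\cL$
containing $v$ form one orbit under $O(W)(\Af)$. Together with Lemma \ref{lem:cube},
this proves all assertions with $O(W)$ in place of $H$.

Each $T_q$ contains a hyperbolic plane, since it has a unimodular summand of rank at least $3$
(at least $4$ if $q=2$). This plane splits off every $L(d)_q$.
Hence the common stabilizer $C\subset O(W)(\Af)$ of the $L(d)$ contains, at each prime,
a reflection and rotations of arbitrary unit spinor norm. It follows that
$O(W)(\Af)=O(W)(\Q)H'C$, where the normal subgroup $H'$ is the image of $H(\Af)$.
If $f$ is a function on $O(W)(\Q)\backslash O(W)(\Af)/C$, then
$y\mapsto\int_\Omega f(gy)\,d\mu(g)$ is invariant under $O(W)(\Q)H'$ on the left and under $C$
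on the right. So it is constant, and equal to the mean value of $f$.
\end{proof}

\subsection{Spectral gaps}
\label{sec:2.4}
Let $X_N$ be the set of classes of pairs $(L,L')$ of $N$-neighbours in $\cL$;
thus $\#X_N\leq hN^m$. For a prime $q\nmid 2\Delta N$, the self-adjoint operator $\cT(q)$ on
functions on $X_N$ replaces $L_q=L'_q$ by each of its neighbours and takes the average.

We also need frames at an auxiliary prime $\ell\nmid 2\Delta N$. We fix a
$\Z_\ell$-lattice $L^0$ isometric to the completions of the members of $\cL$, and we put
\[
G=O(L^0\otimes\Q_\ell),\qquad K=O(L^0),\qquad \gamma=\dim G=\tfrac{n(n+1)}2 .
\]
For $R\geq1$ let $K(R)\subset K$ be the principal congruence subgroup of level $\ell^R$.
Let $\widetilde X_N$ be the set of classes of triples $(L,L',\iota)$, where
$\iota:L^0\to L_\ell$ is an isometry. An element $\alpha\in G$ acts on the right, replacing $\iota$
by $\iota\alpha$ and $L_\ell=L'_\ell$ by $\iota\alpha(L^0)$. We have $\widetilde X_N/K=X_N$.
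Since $K(R)$ is torsion free, $\widetilde X_1/K(R)$ consists of $\asymp\ell^{\gamma R}$
points of equal weight. Constants may depend on $\ell$.

If $\ell\nmid D$, we choose $\iota$ with $\iota(v^0)\in\Z_\ell^\times v$, where $v^0\in L^0$
is one of two fixed vectors, according to the square class of $D$ mod $\ell$. This identifies
$H(\Q_\ell)$ with the spin group $H^0$ of $W^0=(v^0)^\perp\subset L^0\otimes\Q_\ell$, which then acts on $\Omega$ on the right.

We recall a special case of a theorem of Oh \cite[Theorem 1.1]{Oh}.
Consider the group of $\Q_q$-points of an unramified almost simple group of rank at least two with reduced
root system, a hyperspecial subgroup $C$, and a unitary representation $\pi$ in which no nonzero vector is fixed by
all unipotent elements. For $C$-finite unit vectors $x,y$, a positive root $\beta$, and
$g\in CaC$ with $a$ in the positive chamber of the maximal split torus, one has
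\begin{equation}
\label{eq:oh}
|\langle\pi(g)x,y\rangle|\leq
\big(\dim\langle Cx\rangle\dim\langle Cy\rangle\big)^{\frac12}\,
q^{-\frac k2}\Big(1+k\,\frac{q-1}{q+1}\Big),\quad k=|\nu_q(\beta(a))| .
\end{equation}
We put $\lambda_q=2\sqrt q/(q+1)$, so that $\lambda_q<1$ and $\lambda_q\to0$.

\begin{prop}
\label{prop:gap}
a) On the functions of mean zero on $X_N$, the norm of $\cT(q)$ is at most $\lambda_q$.\\
b) Let $x,y\in\widetilde X_1/K(R)$, let $d$ be admissible and prime to $\ell$, and let $q\mid d$ be prime.
The proportion of the $d$-neighbours of $x$ (with unchanged frame) which lie in the class $y$ is
$O(\ell^{-\gamma R}+\lambda_q)$.\\
c) Let $u(t)$ be a nontrivial unipotent one-parameter subgroup of $H^0$, and let $F,F'$ be functions on
$\Omega$ which are bounded by $1$ and fixed by a given open subgroup of $H^0$. Then, for some $0<\delta<1$
and uniformly in $D,F,F'$,
\[
\int_\Omega F(gu(t))F'(g)\,d\mu=\int_\Omega F\,d\mu\int_\Omega F'\,d\mu+O(|t|_\ell^{-\delta}).
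\]
\end{prop}
\begin{proof}
For a) and b) we lift the functions to $SO(V)(\Q)\backslash SO(V)(\Af)$.
The operator $\cT(q)$ belongs to the double coset of $\mathrm{diag}(q,1,\dots,1,q^{-1})$ in
$SO(V)(\Q_q)$, a group of rank at least two. By strong approximation, a function fixed by the unipotent elements
at $q$ factors through the spinor norm. By \eqref{eq:oh} with $k=1$, the norm of $\cT(q)$ is therefore at most
$\lambda_q$ on the orthogonal complement of the spinor characters. The local stabilizers of a pair $(L,L')$
have all units as spinor norms. So only the trivial character occurs on $X_N$, which gives a), and at most two characters
occur on $\widetilde X_1/K(R)$. The proportion in b) is the value at $x$ of $\prod_{q'\mid d}\cT(q')$ applied to the
characteristic function of $y$. The characters contribute $O(\ell^{-\gamma R})$, and their orthogonal
complement contributes at most $\lambda_q$, because $x$ and $y$ have the same weight.

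The group $H^0$ is split of rank $\frac{n-1}2\geq2$, and by strong approximation it fixes only the
constants in $L^2(\Omega)$. So c) follows from \eqref{eq:oh} as well.
\end{proof}

\section{Sums over a random cube}
\label{sec:3}
For a class function $\varphi$ we define a function on $X_N$ by
\[
Y_N(L,L')=Y_N^\varphi(L,L')=\sum_{d\mid N}\varphi(L(d)).
\]
A random element of $X_{Nq}$ is obtained by choosing a random $x\in X_N$ and then a random $q$-neighbour
$x'$ of $x$. In these terms
\begin{equation}
\label{eq:double}
Y_{Nq}=Y_N(x)+Y_N(x').
\end{equation}
We need two estimates which are uniform in $N$. In both we first remove the large primes from $N$, which
leaves finitely many possibilities, and then put them back one at a time.

\begin{prop}
\label{prop:bias}
If $\varphi$ is not constant modulo $\Z$, then
\[
\sup_N|\mathbb{E}\,\e(Y_N^\varphi)|<1 .
\]
\end{prop}
\begin{proof}
Put $f=\e(Y_N)$ and $\beta_N=|\mathbb{E}f|$. Then $\|f-\mathbb{E}f\|_2^2=1-\beta_N^2$, and by
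\eqref{eq:double} and Proposition \ref{prop:gap} a),
\[
\beta_{Nq}=|\mathbb{E}(f\cdot\cT(q)f)|\leq\beta_N^2+\lambda_q(1-\beta_N^2).
\]
As $\beta_1<1$, it follows that $\beta_N<1$ for every $N$. If $\lambda_q\leq\frac14$, we get
$\beta_{Nq}\leq\frac14(1+3\beta_N^2)\leq\max(\frac13,\beta_N)$, and this gives the uniformity.
\end{proof}

\begin{prop}
\label{prop:moments}
If $\varphi\neq0$ has mean zero on $X_1$, then $\mathbb{E}Y_N=0$,
\[
\mathbb{E}Y_N^2=2^{\omega(N)}\Big\langle\prod_{q\mid N}(1+\cT(q))\varphi,\varphi\Big\rangle>0,
\]
and $\mathbb{E}Y_N^4/(\mathbb{E}Y_N^2)^2$ is bounded independently of $N$.
\end{prop}
\begin{proof}
The pair $(L(d),L(d'))$ is a random element of $X_{dd'/(d,d')^2}$. This gives the first
two moments, and the second one is positive because $\lambda_q<1$.
The operator $\cT(q)-\mathbb{E}$ has norm at most $\lambda_q$ on $L^2(X_N)$ and at most $2$ on $L^\infty(X_N)$,
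hence at most $\sqrt{2\lambda_q}$ on $L^4(X_N)$. Writing $Y=Y_N$, we obtain from \eqref{eq:double}
\begin{align*}
\mathbb{E}Y_{Nq}^4&=2\,\mathbb{E}Y^4+8\langle Y^3,\cT(q)Y\rangle+6\langle Y^2,\cT(q)Y^2\rangle\\
&\leq\big(2+8\sqrt{2\lambda_q}+6\lambda_q\big)\mathbb{E}Y^4+6(\mathbb{E}Y^2)^2,
\end{align*}
while $\mathbb{E}Y_{Nq}^2\geq2(1-\lambda_q)\mathbb{E}Y^2$. So the quotient $z_N$ in question satisfies
$z_{Nq}\leq\frac34z_N+2$ for all $q$ beyond an absolute bound.
\end{proof}

\section{The cube attached to a vector}
\label{sec:4}
In this section $D$ is admissible, and $L,v,\Omega,\iota$ are as in Section \ref{sec:2}.

\subsection{Counting vectors}
\label{sec:4.1}
We begin with a single face of the cube.

\begin{lem}
\label{lem:single}
There is a constant $c_1$ such that, whenever $eN\mid D$ and $|f|\leq1$ on $X_N$,
\[
\int_\Omega f\big(gL(e),gL(eN)\big)\,d\mu=\mathbb{E}f+O(N^{c_1}D^{-\frac12}).
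\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:measure} we have to count, for each $i$ and each isotropic line in $L^{(i)}/NL^{(i)}$,
the vectors $v'\in L^{(i)}$ with $Q(v')=D$ which span this line. They are the representations of $D$
by the inverse image of the line in $L^{(i)}$. All these inverse images lie in one genus, so the difference $\vartheta$ of
two of their theta series of degree one is a cusp form of weight $\frac m2$. Any transform of $\vartheta$ under $SL_2(\Z)$
is a sum, with coefficients bounded by $1$, over the nonzero vectors of the two dual lattices, and each of these is
contained in some $N^{-1}L^{(i)\#}$. Hence $\mathrm{Im}(z)^{m/4}|\vartheta(z)|\ll N^{O(1)}$, and Hecke's estimate shows that
the counts differ from one another by $O(N^{O(1)}D^{m/4})$. We compare this with \eqref{eq:rho}
and use $\frac m2-1-\frac m4\geq\frac12$.
\end{proof}

\begin{lem}
\label{lem:pairs}
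Let $\Lambda\in\cL$ and $d\mid D$ with $d\leq\sqrt D$. The number of pairs $v_1,v_2\in\Lambda$ with
$Q(v_1)=Q(v_2)=D$ which span the same line mod $d$ is $O(D^\varepsilon(D/d)^{m-2})$.
\end{lem}
\begin{proof}
By \eqref{eq:rho} we may disregard the pairs with $v_2=\pm v_1$. For the others, $b=B(v_1,v_2)$ is a multiple
of $d$ with $|b|<2D$, which leaves $O(D/d)$ values. Let $\Pi=\Lambda\cap(\Q v_1+\Q v_2)$ and let $k$ be the index of
$\Z v_1+\Z v_2$ in $\Pi$. Then $k\geq d$, so that
\[
\det\Pi=(4D^2-b^2)/k^2\leq4(D/d)^2 .
\]
For given $b$ there are $O(D^\varepsilon)$ values of $k$. Since $v_1$ is primitive,
\[
\Pi=\Z v_1+\Z\Big(\frac tk+c\,\frac{v_1}{2D}\Big),\qquad c\in\Z/2D\Z,
\]
where $t$ is the component of $v_2$ orthogonal to $v_1$. The integrality of $Q$ determines $c^2$ mod $4D$, which leaves at most
$2^{\omega(D)}$ values of $c$. Altogether there are $O(D^{1+\varepsilon}/d)$ isometry classes of triples $(\Pi,v_1,v_2)$.

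By Siegel's theorem each $\Pi$ has $O((\det\Pi)^{\frac{m-3}2+\varepsilon})$ primitive representations by $\Lambda$.
Here we use that the primitive local densities are bounded, and are $1+O(q^{-2})$ for $q\nmid2\Delta\det\Pi$.
The lemma follows.
\end{proof}

The next lemma says that one framed vertex is far from determining another. What matters is that the
exponent exceeds $\gamma$.

\begin{lem}
\label{lem:spread}
Let $\ell\nmid2\Delta D$, let $e_0,e_1$ divide $D$, and put $d=e_0e_1/(e_0,e_1)^2$. Assume that both $d$ and $D/d$ have a prime factor
$\geq\ell^{2\gamma R}$. Then for all $y_0,y_1\in\widetilde X_1/K(R)$ the set
\[
Z=\{g\in\Omega:\ (gL(e_0),g_\ell\iota)\in y_0,\ \ (gL(e_1),g_\ell\iota)\in y_1\}
\]
satisfies $\mu(Z)\ll D^\varepsilon\ell^{-(\gamma+1)R}$.
\end{lem}
\begin{proof}
The reflection $s$ commutes with $H$. It maps $(gL(e_1),g_\ell\iota)$ to $(gL(D/e_1),g_\ell\iota s^0)$, where $s^0\in K$ is the
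reflection in $v^0$. Replacing $e_1$ by $D/e_1$ and $y_1$ by $y_1s^0$ if necessary, we may therefore assume $d\leq\sqrt D$.

Let $(\Lambda,\iota_0)$ represent $y_0$. By Proposition \ref{prop:gap} b), only $O(d^{m-2+\varepsilon}\ell^{-\gamma R})$
isotropic lines in $\Lambda/d\Lambda$ give a neighbour in the class $y_1$. Let $\mathcal V$ be the set of $v'\in\Lambda$ with $Q(v')=D$ which span one of
these lines. Cauchy's inequality and Lemma \ref{lem:pairs} yield
\[
\#\mathcal V\ll D^{\frac m2-1+\varepsilon}\ell^{-\gamma R/2}.
\]
Let $Z'$ be the set of $g$ such that $(gL(e_0),v)\cong(\Lambda,v')$ for some $v'\in\mathcal V$. It contains $Z$, because
$gL(e_1)$ is the $d$-neighbour of $gL(e_0)$ belonging to the line of $v$. By Lemma \ref{lem:measure} and \eqref{eq:rho},
\[
\mu(Z')\leq\#\mathcal V/\varrho(D)\ll D^\varepsilon\ell^{-\gamma R/2}.
\]
The compact group $H^0(\Z_\ell)$ preserves $Z'$, since it changes only the frames. For given $g$, the elements $u$ of this group with
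$gu\in Z$ have their images in at most $\#O(\Lambda)$ cosets of $K(R)$. They thus form a set of Haar measure
$O(\ell^{-R\dim H})$. As $\dim H=\gamma-n$, averaging over $u$ gives
\[
\mu(Z)\ll D^\varepsilon\ell^{-(\gamma-n+\gamma/2)R}.
\]
Finally $\gamma/2=n(n+1)/4\geq n+1$.
\end{proof}

\subsection{The prime factors of $D$}
\label{sec:4.2}
We put $c_0=\max(8m\gamma,4c_1)$.

\begin{defin}
Let $j\geq2$ and $\eta>0$. An admissible $D$ is {\it of type} $(j,\eta)$ if some prime $\ell\leq1/\eta$ does not divide
$2\Delta D$, and if there is a factorization $D=P_1\cdots P_jN$ with primes $P_i$ such that
\begin{equation}
\label{eq:type}
N\geq D^\eta,\qquad P_i\geq N^{c_02^{j-i}}\quad(1\leq i\leq j).
\end{equation}
\end{defin}

We measure sets of admissible numbers with the weights $\kappa^{\omega(D)}$, where $\kappa=1$ or $\kappa=\frac12$,
and we speak of their $\kappa$-density among all admissible numbers. The second choice is suggested by \eqref{eq:mass}.

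\begin{lem}
\label{lem:anatomy}
For every $k\geq2$ there are $k'$ and $\eta$ such that the $D$ which are not of type $(j,\eta)$ for any $j$ with
$k\leq j\leq k'$ have upper $\kappa$-density at most $1/k$, for both values of $\kappa$.
\end{lem}
\begin{proof}
We use the random ordering of prime factors of Donnelly and Grimmett \cite{DG}. The sum of the weights of the admissible $D\leq x$ is
$\sim c\,x(\log x)^{\kappa-1}$ with $c>0$. It follows that the condition on $\ell$ fails only on a set of small density if $\eta$ is small.

Choose $N_0=D\leq x$ at random according to the weights. Given $N_{i-1}>1$, choose a prime $P_i\mid N_{i-1}$ with
probability $\log P_i/\log N_{i-1}$, and put $N_i=N_{i-1}/P_i$ and $y_i=\log N_i/\log x$. Clearly $y_0\to1$ in probability.
Let $j$ be fixed, and let $(y_1,\dots,y_j)$ stay in a compact subset of $\{1>y_1>\dots>y_j>0\}$. Summing over $P_1$ by the prime
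number theorem, we find that a possible value of $(P_2,\dots,P_j,N_j)$ has probability
\[
\sim\frac{\kappa}{c(\log x)^\kappa}\cdot\frac{\kappa^{\omega(N_j)}}{N_j}
\prod_{i=2}^j\frac{\kappa\log P_i}{P_i\log N_{i-1}}.
\]
The coprimality conditions are negligible, as the $P_i$ exceed a fixed power of $x$. By partial summation, $(y_1,\dots,y_j)$ has
the limiting density $\kappa^jy_j^{\kappa-1}/(y_1\cdots y_{j-1})$, which has total mass one. In other words, the quotients
$\log N_i/\log N_{i-1}$ converge in law to independent variables $U_i$ with density $\kappa u^{\kappa-1}$ on $(0,1)$.

With $N=N_j$, the quotient $\log P_i/\log N$ corresponds to $(1-U_i)/(U_i\cdots U_j)$. We extend $(U_i)$ to an independent
sequence with the same law indexed by $\Z$, and we consider the event
\[
\mathcal E_j:\qquad 1-U_i>c_02^{j-i}U_i\cdots U_j\quad\text{for all }i\leq j .
\]
We have
\[
\mathbb{E}\log U_i=-1/\kappa\leq-1<-\log2 .
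\]
So almost surely $2^{j-i}U_i\cdots U_{j-1}$ decays exponentially as $i\to-\infty$, whereas $1-U_i\geq i^{-2}$ for all but finitely many $i$.
Thus
\[
\sup_{i<j}\,2^{j-i}U_i\cdots U_{j-1}/(1-U_i)
\]
is almost surely finite. It is independent of $U_j$, which can be arbitrarily small. Hence
$\mathcal E_j$ has positive probability. The shift is ergodic, so almost surely $\mathcal E_j$ occurs for infinitely many $j>0$.
For large $k'$ and small $\eta$ it is therefore as probable as we please that some $j$ with $k\leq j\leq k'$ satisfies both $\mathcal E_j$ and $U_1\cdots U_j>\eta$.
If we retain only the inequalities with $i\geq1$, this becomes an open condition on $U_1,\dots,U_{k'}$ which corresponds to \eqref{eq:type} with strict inequalities. The lemma follows.
\end{proof}

\subsection{Independence of the faces}
\label{sec:4.3}
Let $D$ be of type $(j,\eta)$ and let $E$ be the set of the $2^{j-1}$ divisors of $P_2\cdots P_j$. For $e\in E$ we have an $H^0$-equivariant map
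\[
x_e:\Omega\longrightarrow\widetilde X_N,\qquad x_e(g)=\big(gL(e),gL(eN),g_\ell\iota\big).
\]
We regard functions on $X_N$ as $K$-invariant functions on $\widetilde X_N$. By Lemma \ref{lem:cube} c),
\begin{equation}
\label{eq:faces}
a_\varphi(gT)=\sum_{e\in E}Y_N^\varphi(x_e(g)).
\end{equation}

\begin{prop}
\label{prop:indep}
Fix $j$ and $\eta$. If $D\to\infty$ through numbers of type $(j,\eta)$, then, uniformly for all functions $f$ on $X_N$ with $|f|\leq1$,
\begin{equation}
\label{eq:indep}
\int_\Omega\prod_{e\in E}f(x_e(g))\,d\mu-(\mathbb{E}f)^{\#E}\longrightarrow0 .
\end{equation}
\end{prop}
\begin{proof}
We take a sequence of numbers $D$ and of functions $f=f_D$, and we are free to pass to subsequences. So we may assume that $\ell$ and
$v^0$ are fixed. We identify $E$ with the set of subsets of $\{2,\dots,j\}$, and we prove \eqref{eq:indep} with $E$ replaced by
any nonempty $A\subset E$, by induction on $\#A$. For $\#A=1$ this follows from Lemma \ref{lem:single}, as $N^{4c_1}\leq D$.

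Let $\#A\geq2$, and let $i$ be the least index such that $P_i$ divides some, but not all, members of $A$. Then $\#A\leq2^{j-i+1}$.
We choose $e_0,e_1\in A$ with $P_i\nmid e_0$ and $P_i\mid e_1$, and we let $R$ be the largest integer with
\[
\ell^R\leq N^{2m\#A}.
\]
By \eqref{eq:type}, both $P_i$ and $P_1$ are at least $N^{8m\gamma2^{j-i}}\geq\ell^{2\gamma R}$. So Lemma \ref{lem:spread}
applies to $e_0,e_1$ and $R$.

For $\alpha=(\alpha_e)\in G^A$ we put
\[
F_\alpha(g)=\prod_{e\in A}f(x_e(g)\alpha_e),\qquad
\Phi(\alpha)=\lim_{D\to\infty}\int_\Omega F_\alpha\,d\mu .
\]
The function $F_\alpha$ depends only on the image of $\alpha$ in the countable set $(G/K)^A$, so we may assume that all these limits exist.
Clearly $\Phi$ is invariant under the diagonal action of $H^0$ on the left. Hence
\[
S=\{\sigma\in G^A:\ \sigma_{e_0}=1,\ \ \Phi(\sigma\alpha)=\Phi(\alpha)\text{ for all }\alpha\}
\]
is a closed subgroup of $G^A$ normalized by $H^0$. We shall show that $S$ is not discrete, and then that it contains
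a unipotent group which moves only some of the coordinates.

{\it Step 1. Unipotent subgroups.}
Let $\mathfrak g$ and $\mathfrak h$ be the Lie algebras of $G$ and $H^0$. We give $\mathfrak g\subset\mathrm{End}(L^0)\otimes\Q_\ell$ and
$\mathfrak g^A$ the maximum norm. As a module for $H^0$ we have $\mathfrak g=\mathfrak h\oplus W^0$, and since $n\geq5$
the two summands are absolutely irreducible and not isomorphic. Take an isotropic $x\in W^0$ and an anisotropic $y\in W^0$ orthogonal to it, and
define $\xi\in\mathfrak h$ by
\[
\xi(z)=B(z,x)y-B(z,y)x .
\]
The split torus of a hyperbolic plane in $W^0\cap y^\perp$ containing $x$ has the weights $-1,0,1$ on $\mathfrak g$, and $\xi$ has weight $1$.
So $(\ad\xi)^3=0$. On the other hand, $(\ad\xi)^2$ is nonzero on $W^0$ because $\xi^2\neq0$, and it is nonzero on $\mathfrak h$
because $\xi$ belongs to an $\mathfrak{sl}_2$-triple. The common kernel of the $H^0$-conjugates of $(\ad\xi)^2$ is a submodule of $\mathfrak g$,
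and so it is zero. We can therefore fix a finite set $\Xi$ of elements of this kind, scaled so that $\|\xi\|\leq1$, and a constant $c>0$ such that
\begin{equation}
\label{eq:shear}
\max_{\xi\in\Xi}\|(\ad\xi)^2w\|\geq c\|w\|\qquad(w\in\mathfrak g^A).
\end{equation}
We write $u_\xi(t)=\exp(t\xi)\in H^0$.

{\it Step 2. Two generic points close to each other.}
We enumerate $(G/K)^A$ and fix $k\geq1$. For $\xi\in\Xi$ and $b\geq1$ let $\mathcal M_{\xi,b}F(g)$ be the average of $F(gu_\xi(t))$ over
$t\in\ell^{-b}(1+\ell^k\Z_\ell)$. By Proposition \ref{prop:gap} c),
\[
\Big\|\mathcal M_{\xi,b}F_\alpha-\int_\Omega F_\alpha\,d\mu\Big\|_2^2\ll_{\alpha,k}\ell^{-\delta b}
\]
uniformly in $D$. We sum over $b$ and apply Chebyshev's inequality. This gives $b_k\geq k$, independent of $D$, and sets $\Omega_k\subset\Omega$ of measure at least $\frac12$ on which
\begin{equation}
\label{eq:generic}
\Big|\mathcal M_{\xi,b}F_\alpha(g)-\int_\Omega F_\alpha\,d\mu\Big|\leq\frac1k
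\end{equation}
for all $\xi\in\Xi$, all $b\geq b_k$, and the first $k$ classes $\alpha$.

Put $r=2b_k+3$. We divide $\Omega_k$ into parts according to the $K(R+k)$-orbit of $x_{e_0}(g)$ and the $K(r)$-orbits of all $x_e(g)$, $e\in A$.
The number of parts is $O_k(N^{m\#A}\ell^{\gamma R})$. Suppose that on each part $x_{e_1}$ stays in one $K(R)$-orbit. Then
Lemma \ref{lem:spread} gives
\[
\tfrac12\ll_kN^{m\#A}\ell^{\gamma R}\cdot D^\varepsilon\ell^{-(\gamma+1)R}\ll D^\varepsilon N^{-m\#A},
\]
which is false for large $D$, since $N\geq D^\eta$. So we can choose a member $D_k\geq k$ of our sequence, with $R\geq r$, and two points $g,g'\in\Omega_k$ in the same
part whose images under $x_{e_1}$ lie in different $K(R)$-orbits. We may write $x_e(g')=x_e(g)\exp(w_e)$, where
$w=(w_e)\in\mathfrak g^A$ has $\|w\|\leq\ell^{-r}$, $\|w_{e_0}\|\leq\ell^{-R-k}$ and $\|w_{e_1}\|>\ell^{-R}$. In particular
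\[
0<\|w\|\leq\ell^{-r},\qquad\|w_{e_0}\|\leq\ell^{-k}\|w\| .
\]

{\it Step 3. $S$ is not discrete.}
We take $\xi\in\Xi$ realizing the maximum in \eqref{eq:shear}, and $b$ with $\ell^{-3}\leq\ell^{2b}\|w\|\leq\ell^{-2}$. Then $b\geq b_k$, and
$z^{(k)}=\frac12\ell^{-2b}(\ad\xi)^2w$ satisfies
\[
c\ell^{-3}\leq\|z^{(k)}\|\leq\ell^{-2},\qquad\|z^{(k)}_{e_0}\|\leq\ell^{-k}.
\]
For $t\in\ell^{-b}(1+\ell^k\Z_\ell)$ we have $x_e(g'u_\xi(t))=x_e(gu_\xi(t))\exp(w_e(t))$, where
\[
w(t)=w-t(\ad\xi)w+\tfrac12t^2(\ad\xi)^2w,\qquad\|w(t)-z^{(k)}\|\leq\ell^{-k}.
\]
Now let $k\to\infty$ along a subsequence on which $z^{(k)}$ tends to a limit $z$. Then $z\neq0$ and $z_{e_0}=0$.
For fixed $\alpha$ and large $k$, the elements $\exp(w(t))\alpha$ and $\exp(z)\alpha$ have the same image in $(G/K)^A$ for all these $t$. Therefore
\[
\mathcal M_{\xi,b}F_\alpha(g')=\mathcal M_{\xi,b}F_{\exp(z)\alpha}(g),
\]
and \eqref{eq:generic} gives $\Phi(\alpha)=\Phi(\exp(z)\alpha)$ in the limit. Thus $S$ contains $\exp(z)$, and hence $\exp(\Z_\ell z)$.

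{\it Step 4. Splitting of $A$.}
The closed subgroup $S$ is an $\ell$-adic Lie group. Its Lie algebra is a nonzero $H^0$-submodule of $\mathfrak g^A$, so it has the form
$(\mathfrak h\otimes I)\oplus(W^0\otimes I')$ with subspaces $I,I'\subset\Q_\ell^A$. From
$[\mathfrak h,\mathfrak h]=[W^0,W^0]=\mathfrak h$ we get $I\cdot I\subset I$ and $I'\cdot I'\subset I$ for the coordinatewise product.
It follows that $I\neq0$. Let $A'$ be the support of a nonzero element of $I$. The characteristic function of $A'$ is a polynomial without constant term in this element,
so it lies in $I$. Note that $e_0\notin A'$.

Fix $\xi\in\Xi$, and let $\sigma(t)\in G^A$ be given by $u_\xi(t)$ in the coordinates in $A'$ and by $1$ in the others. Then $\sigma(t)\in S$ for small $t$, and
conjugation by the torus of Step 1 (lifted to $H^0$) shows that this holds for all $t$. We put
\[
F'=\prod_{e\in A'}f\circ x_e,\qquad F''=\prod_{e\in A\setminus A'}f\circ x_e,
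\]
and we may assume that $\mathbb{E}f$ tends to a limit $\beta$. Proposition \ref{prop:gap} c) and the induction hypothesis give
\[
\Phi(1)=\Phi(\sigma(t))=\lim_{D\to\infty}\int_\Omega F'(gu_\xi(t))F''(g)\,d\mu=\beta^{\#A}+O(|t|_\ell^{-\delta}).
\]
Letting $|t|_\ell\to\infty$, we obtain the assertion for $A$.
\end{proof}

\section{The distribution of the Fourier coefficients}
\label{sec:5}
We call $D$ {\it $k$-good} if it has a factorization $D=P_1\cdots P_jN$ with $j\geq k$ and $\sum_i\lambda_{P_i}\leq1/k$ for which the
left side of \eqref{eq:indep} is at most $1/k$ in absolute value for all $|f|\leq1$. By Lemma \ref{lem:anatomy} and Proposition \ref{prop:indep}, the $D$ which are not
$k$-good have upper $\kappa$-density at most $1/k$. These sets increase with $k$, so each of them has $\kappa$-density zero.
Hence there is a function $k(D)$, tending slowly to infinity, such that
\[
\cD=\{D\text{ admissible}:\ D\text{ is }k(D)\text{-good}\}
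\]
has $\kappa$-density one for $\kappa=1$ and for $\kappa=\frac12$.

For a class function $\varphi\neq0$ of mean zero we define $\sigma_\varphi(D)>0$ by
\[
\sigma_\varphi(D)^2=2^{\omega(D)-1}\Big\langle\prod_{q\mid D}(1+\cT(q))\varphi,\varphi\Big\rangle .
\]

\begin{thm}
\label{th:main}
Let $n\geq5$ be odd, and let $L^{(1)},\dots,L^{(h)}$, $h\geq2$, represent a genus of positive definite maximal even lattices of rank $n+1$ and odd determinant.
There is a set $\cD$ of density one among the admissible numbers with the following property.
For all $M\geq1$ and all $c_1,\dots,c_{h-1}\in\Z$, as $D\to\infty$ in $\cD$,
\[
\mathbb{P}_{T\in\cG_D}\big(a_i(T)\equiv c_i\bmod M\ \text{ for }1\leq i<h\big)\longrightarrow\frac1{M^{h-1}} .
\]
More generally, for every class function $\varphi\neq0$ of mean zero and every $y\in\R$, the probability that these congruences hold together with
$a_\varphi(T)\leq y\,\sigma_\varphi(D)$ tends to
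\[
\frac1{M^{h-1}}\cdot\frac1{\sqrt{2\pi}}\int_{-\infty}^y\exp(-u^2/2)\,du .
\]
\end{thm}
\begin{proof}
For $D\in\cD$ we take a factorization which shows that $D$ is $k(D)$-good. Then $J=2^{j-1}$ tends to infinity.
The operators $1+\cT(q)$ on $X_1$ commute and are positive. So Propositions \ref{prop:gap} a) and \ref{prop:moments} show that
\begin{equation}
\label{eq:var}
Y:=Y_N^\varphi/\sigma_\varphi(D)\quad\text{satisfies}\quad
\mathbb{E}Y=0,\quad\mathbb{E}Y^2\sim J^{-1},\quad\mathbb{E}|Y|^3\ll J^{-\frac32}.
\end{equation}
A character of $(\Z/M\Z)^{h-1}\times\R$, evaluated at
$(a_1(T),\dots,a_{h-1}(T),a_\varphi(T)/\sigma_\varphi(D))$, has the form
$\e(a_\psi(T)+t\,a_\varphi(T)/\sigma_\varphi(D))$. Here $t\in\R$, and $\psi$ is a class function with values in $\frac1M\Z\cap[0,1)$ and
$\psi(L^{(h)})=0$. By Lemma \ref{lem:measure}, \eqref{eq:faces} and the definition of $\cD$, its mean value over $\cG_D$ is
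\[
\big(\mathbb{E}\,\e(Y_N^\psi+tY)\big)^J+o(1).
\]
If $\psi\neq0$, then $\psi$ is not constant modulo $\Z$. By \eqref{eq:var} we have
\[
|\mathbb{E}\,\e(Y_N^\psi+tY)|\leq|\mathbb{E}\,\e(Y_N^\psi)|+O(J^{-\frac12}),
\]
so the mean value tends to zero by Proposition \ref{prop:bias}. If $\psi=0$, then \eqref{eq:var} gives
$\mathbb{E}\,\e(tY)=1-(2\pi^2t^2+o(1))/J$, and the mean value tends to $\exp(-2\pi^2t^2)$.
These limits form the Fourier transform of the product of the uniform and the standard Gaussian measure.
The theorem now follows from L\'evy's continuity theorem.
\end{proof}

As in \cite{Ser2}, we may also count all coefficients up to a bound.

\begin{cor}
\label{cor:det}
The same limits hold, as $x\to\infty$, if $T$ is chosen with weight $1/\#O(T)$ from the union of the $\cG_D$ over all admissible $D\leq x$.
In particular, for every $i\leq h$, every $M$ and every $c$,
\[
\sum_{D\leq x}\ \sum_{\substack{T\in\cG_D\\ a_i(T)\equiv c\bmod M}}\frac1{\#O(T)}
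\ \sim\ \frac1M\sum_{D\leq x}\sum_{T\in\cG_D}\frac1{\#O(T)}
\ \asymp\ \frac{x^{\frac{n+1}2}}{M\sqrt{\log x}} .
\]
\end{cor}
\begin{proof}
By \eqref{eq:rho} and \eqref{eq:mass}, the weight of $\cG_D$ is $\asymp2^{-\omega(D)}D^{\frac{n-1}2}$. This gives the order of the total weight.
It also shows that the $D\notin\cD$ are negligible, since they have $\frac12$-density zero. The case $i=h$ follows by renumbering the classes.
\end{proof}

For even unimodular lattices the theta series have level one, and $h\geq2$ as soon as $n\geq15$. For instance,
the normalized coefficients of any $23$ of the $24$ Niemeier theta series of degree $23$ become independent and uniform modulo every $M$.
The theory of $p$-adic Siegel modular forms gives examples of level one in further degrees.

\begin{cor}
\label{cor:levelone}
Let $p$ be an odd prime, $n\equiv3\pmod 8$, $n\geq11$ and $s\geq1$. There are a genus $\cL$ of determinant $p^2$ and a Siegel modular form
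for $Sp_n(\Z)$ with rational Fourier coefficients, whose coefficients on the $\cG_D$ are $p$-integral and become equidistributed mod $p^s$
as $D\to\infty$ in $\cD$.
\end{cor}
\begin{proof}
Let $L^{(1)}$ be the orthogonal sum of copies of $E_8$ and of a maximal order in the definite quaternion algebra of discriminant $p$.
This lattice is maximal, of determinant $p^2$ and level $p$. We have $h\geq2$, because a positive definite genus of rank at least $11$ has more than one class \cite{Wa}.
By \cite[Theorem 3.4]{BN}, every modular form for $\Gamma_0^n(p)$ with rational coefficients is a $p$-adic limit of such forms of level one, uniformly in the coefficients.
We apply this to $\sum a_1(T)\boldsymbol{q}^T$ and use Theorem \ref{th:main}.
\end{proof}

\begin{rem}
Let $\varphi$ be an integer-valued class function. If $\varphi$ is constant mod $p$, then $a_\varphi$ is constant mod $p$ on each $\cG_D$, by Lemma \ref{lem:cube} c).
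Otherwise Theorem \ref{th:main} shows that $a_\varphi$ becomes equidistributed in $\Z_p$. So for a nonconstant eigenfunction of the neighbour operators,
the exceptional primes are exactly those modulo which it is congruent to a constant.
\end{rem}

\begin{rem}
Some $D$ have to be excluded in Theorem \ref{th:main}: if $D$ is prime, then $a_i(T)\in\{0,1\}$. We do not know whether the
necessary condition $\omega(D)\to\infty$ is also sufficient.
\end{rem}

\end{document}
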